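\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\C{\mathcal C}
\def\A{\mathcal A}
\def\AAA{\mathfrak A}
\def\CCC{\mathbb C}
\def\NNN{\mathbb N}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[On selflessness and strict comparison]{On selflessness of ${\rm C}^*$-algebras with strict comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital simple infinite-dimensional ${\rm C}^*$-algebra with a unique tracial state. We prove that if $A$ has strict comparison, then $A$ is selfless. This is the converse of a theorem of Robert, and it extends Ozawa's theorem for $\mathcal Z$-stable algebras. The proof reads the simultaneous compression identity of Wen, Fang and Yao as the defining relation of a free creation operator. It works for inclusions, and we give three applications. First, selflessness is equivalent to a very weak form of comparison, and every type ${\rm II}_1$ factor is selfless as a ${\rm C}^*$-algebra. Second, for every subfactor of finite index, the number of projections needed to $\varepsilon$-pave all finite sets lies between $\varepsilon^{-2}$ and $4\varepsilon^{-2}+1$. Popa's upper bound had order $[\M:\N]\varepsilon^{-4}$. Third, if an exact group acts strongly outerly on an algebra $A$ as above, then the reduced crossed product is selfless, and so has strict comparison and stable rank one.
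\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,\tau)$ be a type ${\rm II}_1$ factor and let $x_1,\dots,x_n\in\M$. Wen, Fang and Yao \cite{WFY} split the identity into finitely many nonzero projections $p$ such that $px_jp=\tau(x_j)p$ for all $j$. They deduced that every element of trace zero is a commutator, and a uniform norm bound was later obtained in \cite{Wang}. Their identity can be read in another way. If $v$ is a partial isometry with range under $p$, then
\begin{equation}\label{eq:key}
v^*x_jv=\tau(x_j)v^*v .
\end{equation}
For an isometry $v$, this is the relation satisfied by a free creation operator, and it controls the operator norms of polynomials in $v+v^*$. A finite algebra contains no proper isometry. We show that solutions of \eqref{eq:key} with small support can replace one, and we use them to solve the following problem.

Let $A\neq\CCC$ be a unital ${\rm C}^*$-algebra with a faithful tracial state $\tau$. Write $A\langle\sigma\rangle$ for the reduced free product of $A$ with the ${\rm C}^*$-algebra of a standard semicircular element $\sigma$. Following Robert \cite{Rob}, $(A,\tau)$ is \emph{selfless} if the diagonal embedding of $A$ into some norm ultrapower extends to a trace-preserving embedding of $A\langle\sigma\rangle$. This is an operator norm version of Popa's theorem \cite{Pop95} on free independence in tracial ultrapowers. Robert proved that a selfless tracial algebra is simple, has a unique tracial state and has strict comparison. Selflessness has since become the main tool for proving strict comparison beyond the nuclear setting, starting with the reduced ${\rm C}^*$-algebras of finitely generated free groups \cite{AGKP}.

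The question of the converse goes back to \cite{Rob}, where selflessness was proved for the Jiang--Su algebra $\mathcal Z$ and for UHF algebras of infinite type. The best general result known to us is due to Ozawa \cite{Oza}. He proved that simple $\mathcal Z$-stable uniquely tracial algebras are selfless, as are simple purely infinite algebras. We prove the converse in full, with no assumption of $\mathcal Z$-stability, exactness or separability.

\begin{Theorem}[Main Theorem]\label{T:main}
Let $A$ be a unital simple infinite-dimensional ${\rm C}^*$-algebra with a unique tracial state $\tau$. If $A$ has strict comparison with respect to $\tau$, then $(A,\tau)$ is selfless.
\end{Theorem}

Popa's theorem gives an element $s_0$ of the norm ultrapower which is free from $A$ modulo the ideal of elements of zero $2$-norm. Polynomials in $s_0$ can have too large a norm only inside that ideal. There we solve \eqref{eq:key} repeatedly and add up the solutions to form a creation operator $T$. We then replace $s_0$ by
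\[
(1-e)^{1/2}s_0+e^{1/2}(T+T^*),
\]
where $e$ is a suitable central element of the ideal.

Several ingredients come from earlier work. Ozawa \cite{Oza} used the universal property of Toeplitz--Pimsner algebras to prove selflessness. Lifting through the trace-kernel ideal is the strategy of Schafhauser \cite{Sch}, and we use the $\sigma$-ideal technique of Kirchberg and R\o rdam \cite{KR}. Our use of comparison follows the excision argument of Matui and Sato \cite{MS}. Moving along a homotopy by means of a quasicentral approximate unit is an idea of Voiculescu \cite{Voi}; see also \cite{Shu}. Approximate forms of \eqref{eq:key} go back to Popa's local quantization principle. An approximate form is enough as input to Lemma~\ref{L:compress}, and we use one for proper inclusions.

We prove the main theorem in a relative form, Theorem~\ref{T:relative}, which has three applications.\\

Application to comparison and to type ${\rm II}_1$ factors.

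Strict comparison asks that $a\precsim b$ whenever $d_\tau(a)<d_\tau(b)$. Weaker conditions which allow a multiplicative constant were studied in \cite{KR}. Our proof needs only that very small elements are dominated by large ones, with no control of the rate. We conclude that this condition already implies selflessness, hence strict comparison and stable rank one. (Stable rank one was derived from strict comparison by Lin \cite{Lin}.) We also find that every type ${\rm II}_1$ factor is selfless as a ${\rm C}^*$-algebra.\\

Application to the paving size of a subfactor.

Let $\N\subseteq\M$ be type ${\rm II}_1$ factors with $[\M:\N]<\infty$, and put $\C=\N'\cap\M$. Popa \cite{Pop99} proved the relative Dixmier property for such inclusions. In \cite{Pop23} he showed that for every finite set $F\subseteq\M$ and $\varepsilon>0$ there are projections $p_1,\dots,p_r\in\N$ with sum $1$ such that
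\begin{equation}\label{eq:pave}
\Big\|\sum_{i=1}^r p_ixp_i-E_\C(x)\Big\|\leq\varepsilon\|x-E_\C(x)\|\qquad(x\in F),
\end{equation}
and $r\leq\lceil16\varepsilon^{-2}\rceil\lceil4[\M:\N]\varepsilon^{-2}\rceil$. He proposed the least possible $r$, the paving size, as an invariant of the subfactor. His estimate leaves open its order of growth and whether it grows with the index. For maximal abelian subalgebras, the order $\varepsilon^{-2}$ was conjectured by Popa and Vaes \cite{PV1,PV2}, and a proof is given in \cite{OAI}. That result concerns the strong operator topology, whereas \eqref{eq:pave} is a norm estimate.

We show that the paving size for finite sets lies between $\varepsilon^{-2}$ and $4\varepsilon^{-2}+1$ for every subfactor of finite index. This determines its order and shows that it is bounded independently of the index. We do not determine the best constant.\\

Application to reduced crossed products.

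Matui and Sato \cite{MS2} proved that strongly outer actions of certain amenable groups on suitable nuclear algebras have $\mathcal Z$-stable crossed products, which therefore have strict comparison. We show that if $B$ is as in Theorem~\ref{T:main}, then $B\rtimes_r\Gamma$ is selfless for every strongly outer action of every exact group $\Gamma$. The algebra need not be nuclear and the group need not be amenable. In the irreducible case, our second and third applications produce selfless inclusions in the sense of \cite{HKPR}.\\

Section 2 collects the results that we quote. Section 3 contains the proof of the main theorem and of its relative form. The three applications are proved in Section 4.

\section{Preliminaries}

Inclusions and representations are unital, and $\omega$ is a free ultrafilter on $\NNN$. The norm ultrapower of a ${\rm C}^*$-algebra $A$ is denoted by $A_\omega$, and the tracial ultrapower of a type ${\rm II}_1$ factor $\M$ by $\M^\omega$. Traces induced by $\tau$ are again written $\tau$.

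For $a,b\in A_+$, we write $a\precsim b$ if $r_k^*br_k\to a$ for some $r_k\in A$, and we put $d_\tau(a)=\lim_k\tau(a^{1/k})$. \emph{Strict comparison with respect to $\tau$} means that $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$ in all matrix algebras over $A$. It implies the following condition, with $\beta=\gamma$.
\begin{enumerate}
\item[(S)] For every $\gamma>0$ there is $\beta>0$ such that $a\precsim b$ whenever $a,b\in A_+$ satisfy $d_\tau(a)<\beta$ and $d_\tau(b)>\gamma$.
\end{enumerate}

Let $D$ be a ${\rm C}^*$-algebra with a faithful tracial state $\tau$. Let $\C\subseteq D$ be a finite-dimensional subalgebra and let $E_\C$ be the trace-preserving expectation onto $\C$. We write
\[
D\langle\sigma\rangle=D*_\C\big(\C\otimes C[-2,2]\big)
\]
for the reduced amalgamated free product. Here $C[-2,2]$ carries the semicircle law and $\sigma$ is the identity function. The trace $\tau\circ E_\C$ on $D\langle\sigma\rangle$ is faithful. Hence any element of a ${\rm C}^*$-algebra with a faithful trace which has the same joint moments with $D$ as $\sigma$ generates with $D$ a copy of $D\langle\sigma\rangle$. In particular, $D_1\langle\sigma\rangle\subseteq D\langle\sigma\rangle$ when $\C\subseteq D_1\subseteq D$.

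In $D\langle\sigma_0\rangle\langle\sigma_1\rangle$, the algebra $\C\otimes C^*(1,\sigma_0,\sigma_1)$ is free from $D$ over $\C$, and $\sigma_0,\sigma_1$ are free standard semicircular elements. So for each $c\in[0,1]$ there is an embedding which fixes $D$ and satisfies
\begin{equation}\label{eq:rotate}
D\langle\sigma\rangle\longrightarrow D\langle\sigma_0\rangle\langle\sigma_1\rangle,\qquad
\sigma\longmapsto(1-c)^{1/2}\sigma_0+c^{1/2}\sigma_1 .
\end{equation}

\begin{Theorem}\label{T:WFY}{\rm (Main Theorem of \cite{WFY})}
For elements $x_1,\dots,x_n$ of a type ${\rm II}_1$ factor, there are finitely many nonzero projections $p_i$ with sum $1$ such that $p_ix_jp_i=\tau(x_j)p_i$ for all $i$ and $j$.
\end{Theorem}

\begin{Theorem}\label{T:Popa}{\rm (a case of the main theorem of \cite{Pop14})}
Let $\N\subseteq\M$ be type ${\rm II}_1$ factors such that $\C=\N'\cap\M$ is finite-dimensional. Let $D\subseteq\M^\omega$ be a separable ${\rm C}^*$-algebra containing $\C$. Then there is a diffuse abelian von Neumann algebra $\A\subseteq\N^\omega$ such that $D$ and $\C\vee\A$ are free over $\C$.
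\end{Theorem}

In this situation $(\N^\omega)'\cap\M^\omega=\C$, and $E_\C(a)=\tau(a)1$ for $a\in\N^\omega$.

\begin{Theorem}\label{T:Robert}{\rm (\cite{Rob})}
If $\tau$ is a faithful tracial state and $(A,\tau)$ is selfless, then $A$ is simple, $\tau$ is its only tracial state, $A$ has strict comparison with respect to $\tau$, and $A$ has stable rank one.
\end{Theorem}

\begin{Lemma}\label{L:Toeplitz}{\rm (\cite{Pim}; see Example 4.6.11 and Section 4.8 of \cite{BO})}
Let $\C\subseteq D$ be as in the definition of $D\langle\sigma\rangle$, and let $\pi$ be a representation of $D$ on $H$. Suppose that $T\in B(H)$ satisfies
\[
T^*\pi(d)T=\pi(E_\C(d))\qquad(d\in D).
\]
Then $\pi$ extends to a representation of $D\langle\sigma\rangle$ which sends $\sigma$ to $T+T^*$.
\end{Lemma}

Indeed, the universal ${\rm C}^*$-algebra for this relation is the Toeplitz--Pimsner algebra of the correspondence $D\otimes_\C D$. It is the reduced free product over $\C$ of $D$ and $\C\otimes\mathcal T$, where $\mathcal T$ is the Toeplitz algebra with its vacuum state. In it, $D$ and $T+T^*$ generate $D\langle\sigma\rangle$.

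The next estimate is well known; a sharper form appears in \cite{PV1}. We include its short proof.

\begin{Lemma}\label{L:free}
Let $D_1,D_2$ be ${\rm C}^*$-subalgebras of a tracial von Neumann algebra which contain $\C$ and are free over $\C$. If $x\in D_1$ has $E_\C(x)=0$ and $p\in D_2$ is a projection with $E_\C(p)=\alpha1$, then $\|pxp\|\leq2\alpha^{1/2}\|x\|$.
\end{Lemma}

\begin{proof}
On $L^2(W^*(D_1,D_2))$, let $P$ be the projection onto the closed span of the reduced words whose first letter is in $D_1\ominus\C$. Freeness gives $(1-P)x(1-P)=0$ and $P(p-\alpha)P=0$. Thus $\|Pp\|\leq\alpha^{1/2}$, and $pxp=pPxp+p(1-P)xPp$.
\end{proof}

\begin{Lemma}\label{L:test}{\rm (Kirchberg's $\varepsilon$-test, Lemma 3.1 of \cite{KR})}
Let $X$ be a set and let $f^{(k)}_n:X\to[0,\infty)$, $k,n\in\NNN$, be functions. Suppose that for all $m$ and $\varepsilon>0$ there is a sequence $(x_n)$ in $X$ with $\lim_\omega f_n^{(k)}(x_n)<\varepsilon$ for $k\leq m$. Then there is a sequence $(x_n)$ with $\lim_\omega f_n^{(k)}(x_n)=0$ for all $k$.
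\end{Lemma}

\section{Main theorem}

\begin{Theorem}\label{T:relative}
Let $B\subseteq A$ be ${\rm C}^*$-algebras and let $\tau$ be a faithful tracial state on $A$. Assume that the weak closures $\N\subseteq\M$ of $B\subseteq A$ in the GNS representation are type ${\rm II}_1$ factors, that $\C=\N'\cap\M$ is contained in $A$, and that $B$ satisfies {\rm (S)}. Assume also one of the following.
\begin{enumerate}
\item There are a trace-preserving conditional expectation $E:A\to B$ and $\lambda>0$ such that $E(a)\geq\lambda a$ for all $a\in A_+$.
\item $A=B\rtimes_r\Gamma$ for an exact discrete group $\Gamma$, the canonical expectation onto $B$ preserves $\tau$, and $\C=\CCC$.
\end{enumerate}
Then $\C$ is finite-dimensional, and for every separable ${\rm C}^*$-algebra $A_0$ with $\C\subseteq A_0\subseteq A$ there is a trace-preserving embedding
\[
\theta:A_0\langle\sigma\rangle\longrightarrow A_\omega
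\]
such that $\theta(a)=a$ for $a\in A_0$ and $\theta(\sigma)\in B_\omega$.
\end{Theorem}

In case (1), the inequality extends to $\M$ by Kaplansky's density theorem. A nonzero projection $p\in\C$ then satisfies $\tau(p)1=E_\N(p)\geq\lambda p$, so $\tau(p)\geq\lambda$. Thus $\C$ is finite-dimensional in both cases.

For the rest of the proof, put
\[
\AAA=C^*(A,B_\omega)\subseteq A_\omega,\qquad
J=\{x\in\AAA:\tau(x^*x)=0\},\qquad J_B=J\cap B_\omega .
\]
The natural map $q:\AAA\to\M^\omega$ has kernel $J$, and $q(B_\omega)=\N^\omega$ by Kaplansky's theorem. The map $\Phi=E_\C\circ q$ is a conditional expectation of $\AAA$ onto $\C$ which vanishes on $J$. Note that $\C$ commutes with $B_\omega$.

Hypotheses (1) and (2) are used only for the finite dimension of $\C$ and in the following lemma.

\begin{Lemma}\label{L:unit}
Every approximate unit of $J_B$ is an approximate unit of $J$. Moreover, for every separable ${\rm C}^*$-algebra $D\subseteq\AAA$ there is a positive contraction $e\in J_B$ which commutes with $D$ and satisfies $ex=x$ for all $x\in D\cap J$.
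\end{Lemma}

\begin{proof}
In case (1), $E$ induces a trace-preserving expectation $A_\omega\to B_\omega$ which satisfies the same inequality. If $x\in J$, then $E(xx^*)\in J_B$. For a positive contraction $e\in J_B$ we have
\[
\|(1-e)x\|^2\leq\lambda^{-1}\|(1-e)E(xx^*)(1-e)\|,
\]
and the first assertion follows.

In case (2), evaluation at each coordinate defines a surjective homomorphism $\Theta:\ell^\infty(\NNN,B)\rtimes_r\Gamma\to\AAA$. Let $K\subseteq\ell^\infty(\NNN,B)$ be the preimage of $J_B$, which is an invariant ideal. Suppose that $\Theta(y)\in J$. Then the canonical expectation of $y^*y$ lies in $K$. Since the canonical expectation of a reduced crossed product is faithful, $y$ has image zero in $(\ell^\infty(\NNN,B)/K)\rtimes_r\Gamma$. Exactness of $\Gamma$ means that the reduced crossed product preserves short exact sequences \cite{KW}, so $y\in K\rtimes_r\Gamma$. Hence $J$ is the closed span of the sets $J_Bu_g$, $g\in\Gamma$, and the first assertion follows again.

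The convex hull of an approximate unit of $J$ contains an approximate unit which is quasicentral in $\AAA$ \cite{Arv}. So $J$ has such an approximate unit consisting of positive contractions in $J_B$. Let $(d_j)$ be dense in $D$ and let $k$ be a strictly positive element of $D\cap J$. Any finitely many of the conditions
\[
\tau(e)=0,\qquad(1-e)k=0,\qquad[e,d_j]=0\quad(j\in\NNN)
\]
can be met to any accuracy by a positive contraction $e\in B_\omega$. By Lemma~\ref{L:test}, they can all be met exactly.
\end{proof}

The next lemma carries the identity \eqref{eq:key} from the tracial ultrapower into the ideal $J_B$, where it holds for a whole separable algebra at once.

\begin{Lemma}\label{L:compress}
Let $D\subseteq\AAA$ be a separable unital ${\rm C}^*$-algebra and let $g\in J_B$ be a positive contraction. Then there is $t\in J_B$ such that
\[
t^*dt=\Phi(d)g\qquad(d\in D).
\]
\end{Lemma}

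\begin{proof}
Fix contractions $d_1,\dots,d_m\in D$ and $0<\delta<1$. We will find $t\in B_\omega$ with $\|t\|\leq2$ and
\begin{equation}\label{eq:approx}
\|t^*d_jt-\Phi(d_j)g\|\leq10\delta\qquad(1\leq j\leq m).
\end{equation}
Lemma~\ref{L:test} then gives an exact solution in $B_\omega$ for all $d\in D$. It lies in $J_B$ because $t^*t=g$.

There is a nonzero projection $p\in\N^\omega$ with
\[
\|p\,q(d_j)\,p-\Phi(d_j)p\|\leq\delta\qquad(1\leq j\leq m).
\]
When $\N=\M$, Theorem~\ref{T:WFY} applied to $\M^\omega$ gives such a projection with no error. When $\N\neq\M$, apply Theorem~\ref{T:Popa} to the algebra generated by $\C$ and the $q(d_j)$, choose $p\in\A$ of trace $\delta^2/16$, and use Lemma~\ref{L:free}.

Lift $p$ to a positive contraction $f\in B_\omega$ and put $y_j=f(d_j-\Phi(d_j))f$. Then $\|q(y_j)\|\leq\delta$. By the first assertion of Lemma~\ref{L:unit}, there is a positive contraction $e\in J_B$ with $\|(1-e)y_j(1-e)\|\leq2\delta$ for all $j$. Thus the contraction $h=f(1-e)\in B_\omega$ satisfies
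\begin{equation}\label{eq:h}
q(h)=p,\qquad\|h^*(d_j-\Phi(d_j))h\|\leq2\delta .
\end{equation}

Represent $h$ by contractions $h_n\in B$ and $g$ by positive contractions $g_n\in B$. Put $b_n=(h_n^*h_n-\frac12)_+$. Along $\omega$ we have
\[
d_\tau(b_n)\geq\tau(b_n)\to\tfrac12\tau(p)>0,\qquad
d_\tau((g_n-\delta)_+)\leq\delta^{-1}\tau(g_n)\to0 .
\]
By (S), $(g_n-\delta)_+\precsim b_n$ for all $n$ in some set belonging to $\omega$. For these $n$, choose $r_n\in B$ with $\|r_n^*b_nr_n-(g_n-\delta)_+\|\leq\delta$.

Let $\varphi$ be the continuous function on $[0,1]$ which vanishes on $[0,\frac12]$ and equals $((\xi-\frac12)/\xi)^{1/2}$ for $\xi\geq\frac12$. Put $z_n=\varphi(h_n^*h_n)r_n$ for the above $n$, and $z_n=0$ for the others. Since $\xi\varphi(\xi)^2=(\xi-\frac12)_+$ and $\varphi(\xi)^2\leq2(\xi-\frac12)_+$, for the above $n$ we get
\[
z_n^*h_n^*h_nz_n=r_n^*b_nr_n,\qquad\|z_n\|^2\leq2\|r_n^*b_nr_n\|\leq4 .
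\]
So $z=(z_n)$ defines an element of $B_\omega$, and $t=hz$ satisfies $\|t\|\leq2$ and $\|t^*t-g\|\leq2\delta$. As $\Phi(d_j)$ commutes with $t$,
\[
t^*d_jt-\Phi(d_j)g=z^*h^*(d_j-\Phi(d_j))hz+\Phi(d_j)(t^*t-g).
\]
Together with \eqref{eq:h}, this proves \eqref{eq:approx}.
\end{proof}

We now add up such elements. Each one has its range outside the region covered so far, and the next one is defined on the enlarged region.

\begin{Lemma}\label{L:creation}
Let $D\subseteq\AAA$ be a separable ${\rm C}^*$-algebra containing $\C$. There are a positive contraction $e\in J_B$ and a contraction $T\in B_\omega$ such that
\begin{enumerate}
\item[(a)] $e$ commutes with $D$, and $ex=x$ for all $x\in D\cap J$;
\item[(b)] $e\,(T^*dT-\Phi(d))=0$ for all $d\in D$;
\item[(c)] $eT=Te$.
\end{enumerate}
\end{Lemma}

\begin{proof}
These requirements amount to countably many conditions. By Lemma~\ref{L:test}, it is enough to find, for each $L\in\NNN$, elements $e$ and $T$ which satisfy (a), (b) and $\|[e,T]\|\leq2/L$.

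Put $e_0=0$. We choose $e_1,t_1,e_2,t_2,\dots$ in $J_B$ in this order. Let $e_k$ be given by Lemma~\ref{L:unit} for the algebra generated by $D$ and all $e_j,t_j$ with $j<k$. Then $e_k$ commutes with $D$ and is a unit for $D\cap J$ and for these $e_j,t_j$. In particular the $e_k$ commute with each other, and $g_k=e_k-e_{k-1}$ is a positive contraction. Let $t_k$ be given by Lemma~\ref{L:compress} for $C^*(D,e_k)$ and $g_k$. Then
\begin{equation}\label{eq:tk}
t_k^*dt_k=\Phi(d)g_k\quad(d\in D),\qquad e_kt_k=0 .
\end{equation}
The last equality holds because $t_k^*e_kt_k=\Phi(e_k)g_k=0$.

For $l<k$ and $d\in D$,
\begin{equation}\label{eq:orth}
t_k^*dt_l=t_k^*de_kt_l=t_k^*e_kdt_l=0 .
\end{equation}
Taking adjoints gives the same for $l>k$. Define
\[
T=\sum_{k=1}^{L+1}t_k,\qquad e=\frac1L\sum_{j=1}^Le_j .
\]
By \eqref{eq:tk} and \eqref{eq:orth}, $T^*dT=\Phi(d)e_{L+1}$ for $d\in D$. So $T$ is a contraction, and (b) holds because $ee_{L+1}=e$. Property (a) holds for each $e_j$ with $j\geq1$, and therefore for $e$.

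It remains to estimate the commutator. If $j>k$, then $e_jt_k=t_k=t_ke_j$. If $j\leq k$, then $e_je_k=e_j$ or $j=k$, so $e_jt_k=0$. If $j\leq k-2$, then $g_ke_j=0$, and so $t_ke_j=0$ because $t_k^*t_k=g_k$. Consequently
\[
[e,T]=-\frac1L\Big(\sum_{j=1}^Lt_je_j+\sum_{j=1}^Lt_{j+1}e_j\Big).
\]
By \eqref{eq:orth} with $d=1$,
\[
\Big\|\sum_{j=1}^Lt_je_j\Big\|^2=\Big\|\sum_{j=1}^Le_jg_je_j\Big\|\leq\Big\|\sum_{j=1}^Lg_j\Big\|\leq1 .
\]
The second sum is bounded in the same way. Hence $\|[e,T]\|\leq2/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:relative}]
Apply Theorem~\ref{T:Popa} to $A_0\subseteq\M^\omega$, and choose a standard semicircular element $\bar s\in\A$. Lift it to a self-adjoint element $s_0\in B_\omega$, and put $D=C^*(A_0,s_0)$. The trace of $\M^\omega$ is faithful, so
\begin{equation}\label{eq:quot}
D/(D\cap J)\cong C^*(A_0,\bar s)\cong A_0\langle\sigma_0\rangle .
\end{equation}
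Under this identification $s_0$ goes to $\sigma_0$, and $\Phi$ induces $E_\C$. Take $e$ and $T$ from Lemma~\ref{L:creation}, and define the self-adjoint element
\[
s=(1-e)^{1/2}s_0+e^{1/2}(T+T^*)\in B_\omega .
\]

Let $\pi$ be an irreducible representation of $C^*(D,e,T)$. Since $e$ is central in this algebra, $\pi(e)=c1$ for some $c\in[0,1]$. We claim that $\pi|_{A_0}$ extends to a representation of $A_0\langle\sigma\rangle$ which sends $\sigma$ to $\pi(s)$. There are three cases.

Suppose that $c=1$. Then $\pi(s)=\pi(T)+\pi(T)^*$. By (b), $\pi(T)^*\pi(a)\pi(T)=\pi(E_\C(a))$ for $a\in A_0$. The claim follows from Lemma~\ref{L:Toeplitz}.

Suppose that $c=0$. By (a), $\pi$ vanishes on $D\cap J$. Since $\pi(s)=\pi(s_0)$, the claim follows from \eqref{eq:quot}.

Suppose that $0<c<1$. Again $\pi$ vanishes on $D\cap J$ by (a), so $\pi|_D$ defines a representation of $A_0\langle\sigma_0\rangle$. By (b), $\pi(T)$ satisfies the hypothesis of Lemma~\ref{L:Toeplitz} for this representation. We obtain a representation of $A_0\langle\sigma_0\rangle\langle\sigma_1\rangle$ with
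\[
\sigma_0\mapsto\pi(s_0),\qquad\sigma_1\mapsto\pi(T)+\pi(T)^*.
\]
Its composition with the embedding \eqref{eq:rotate} sends $\sigma$ to $\pi(s)$. This proves the claim.

Let $f$ be a noncommutative polynomial in one variable with coefficients in $A_0$. By the claim,
\[
\|f(s)\|=\sup_\pi\|\pi(f(s))\|\leq\|f(\sigma)\| .
\]
Thus $f(\sigma)\mapsto f(s)$ extends to a $*$-homomorphism $\theta:A_0\langle\sigma\rangle\to\AAA$. Since $q(e)=0$, we have $q(s)=\bar s$. So $q\circ\theta$ is the trace-preserving isomorphism of $A_0\langle\sigma\rangle$ onto $C^*(A_0,\bar s)$. Therefore $\theta$ is injective and preserves the trace.
\end{proof}

When $\C=\CCC$, the conclusion of Theorem~\ref{T:relative} implies that $(A,\tau)$ is selfless. If $A$ is separable, take $A_0=A$. In general, consider a finite set $F$ of polynomials with coefficients in $A$ and a number $\varepsilon>0$. The theorem gives a self-adjoint $s\in B$ with $\|s\|\leq2$ and
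\[
\big|\,\|f(s)\|-\|f(\sigma)\|\,\big|<\varepsilon,\qquad|\tau(f(s))-\tau(f(\sigma))|<\varepsilon\qquad(f\in F).
\]
Take an ultrafilter on the directed set of pairs $(F,\varepsilon)$ which contains every tail. These elements define the required embedding of $A\langle\sigma\rangle$ into the corresponding ultrapower.

\begin{proof}[Proof of Theorem~\ref{T:main}]
The trace is faithful because $A$ is simple. The weak closure of $A$ is a factor because the trace is unique, and it has type ${\rm II}_1$ because $A$ is infinite-dimensional. Strict comparison implies (S). Apply case (1) of Theorem~\ref{T:relative} with $B=A$, and use the preceding paragraph.
\end{proof}

For a UHF algebra, Theorem~\ref{T:relative} embeds $C^*_r(\mathbb F_2)$ into the norm ultrapower. This recovers the theorem of Haagerup and Thorbj\o rnsen \cite{HT} that $C^*_r(\mathbb F_2)$ is MF, without norm estimates for random matrices.

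\section{Applications}

We begin with the characterization of selfless tracial algebras.

\begin{Theorem}\label{T:char}
Let $A$ be a unital ${\rm C}^*$-algebra with a faithful tracial state $\tau$ whose GNS representation generates a type ${\rm II}_1$ factor. The following conditions are equivalent.
\begin{enumerate}
\item $(A,\tau)$ is selfless.
\item $A$ has strict comparison with respect to $\tau$.
\item $A$ satisfies {\rm (S)}.
\end{enumerate}
They imply that $A$ is simple, has a unique tracial state and has stable rank one. They hold for every type ${\rm II}_1$ factor.
\end{Theorem}

\begin{proof}
Theorem~\ref{T:Robert} shows that (1) implies (2) and the further properties. Clearly (2) implies (3). Theorem~\ref{T:relative} with $B=A$ shows that (3) implies (1).

Let $a,b$ be positive elements of a type ${\rm II}_1$ factor with $d_\tau(a)<d_\tau(b)$. For small $\eta>0$, the spectral projection $p$ of $b$ for $(\eta,\infty)$ has larger trace than the support projection of $a$. Comparison of projections gives $a\precsim p\precsim b$. So (3) holds.
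\end{proof}

For an inclusion $\N\subseteq\M$ of type ${\rm II}_1$ factors, let $n(\N\subseteq\M;\varepsilon)$ be the least $r$ such that every finite set $F\subseteq\M$ satisfies \eqref{eq:pave} for some projections $p_1,\dots,p_r\in\N$ with sum $1$. The next theorem determines the order of this paving size from \cite{Pop23}. The lower bound is an $L^2$ estimate of the kind used for maximal abelian subalgebras in \cite{PV2}.

\begin{Theorem}\label{T:paving}
Let $\N\subseteq\M$ be type ${\rm II}_1$ factors with $[\M:\N]<\infty$, and let $0<\varepsilon<1$. Then
\[
\varepsilon^{-2}\leq n(\N\subseteq\M;\varepsilon)\leq\lfloor4\varepsilon^{-2}\rfloor+1 .
\]
In particular, put $r=\lfloor4\varepsilon^{-2}\rfloor+1$ and $\C=\N'\cap\M$. For every finite set $F\subseteq\M$ there is a unitary $U\in\N$ with $U^r=1$ and
\[
\Big\|\frac1r\sum_{j=0}^{r-1}U^{-j}xU^j-E_\C(x)\Big\|\leq\varepsilon\|x-E_\C(x)\|\qquad(x\in F).
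\]
\end{Theorem}

\begin{proof}
Since $\C$ commutes with $\N$, we may assume that $E_\C(x)=0$ and $x\neq0$ for all $x\in F$. Choose projections $f_1,\dots,f_r\in\N$ of trace $1/r$ with sum $1$. Let $A_0$ be the ${\rm C}^*$-algebra generated by $\C$, $F$ and the $f_i$. The Pimsner--Popa inequality $E_\N(a)\geq[\M:\N]^{-1}a$ for $a\geq0$ \cite{PP} and Theorem~\ref{T:char} show that case (1) of Theorem~\ref{T:relative} applies with $B=\N$ and $A=\M$. Let $\theta$ be the resulting embedding, and represent $\theta(\sigma)$ by self-adjoint elements $s_n\in\N$.

Let $G$ be the distribution function of the semicircle law and put $u=\exp(2\pi iG(\sigma))$. This unitary commutes with $\C$ and satisfies $E_\C(u)=0$. The algebra $D_2=u\,C^*(\C,f_1,\dots,f_r)\,u^*$ is free from $A_0$ over $\C$, because an alternating product of centered elements of $D_2$ and $A_0$ is a reduced word in $A_0\ominus\C$ and $u^{\pm1}$. Also $E_\C(uf_iu^*)=r^{-1}1$. By Lemma~\ref{L:free},
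\[
\|(uf_iu^*)\,x\,(uf_iu^*)\|\leq2r^{-1/2}\|x\|<\varepsilon\|x\|\qquad(x\in F,\ 1\leq i\leq r).
\]
The unitaries $u_n=\exp(2\pi iG(s_n))\in\N$ represent $\theta(u)$. So for some $n$, the projections $p_i=u_nf_iu_n^*$ satisfy $\|p_ixp_i\|<\varepsilon\|x\|$ for all $i$ and all $x\in F$. This proves \eqref{eq:pave}. For the unitary $U=\sum_{k=1}^r\exp(2\pi ik/r)p_k$, the average in the statement equals $\sum_kp_kxp_k$.

For the lower bound, take a unital copy of $M_k(\CCC)$ in $\N$, where $k=2^m$. Let $W$ be the set of the $k^2$ tensor products of Pauli matrices in it, and let $F=W\setminus\{1\}$. Each $w\in F$ is a self-adjoint unitary with $E_\C(w)=0$. The map $E'(y)=k^{-2}\sum_{w\in W}wyw$ is the trace-preserving expectation of $\N$ onto $M_k(\CCC)'\cap\N$. If $p$ belongs to a partition satisfying \eqref{eq:pave} for $F$, then $\|pwp\|\leq\varepsilon$ for $w\in F$. Hence
\[
\tau(p)^2\leq\|E'(p)\|_2^2=\frac1{k^2}\sum_{w\in W}\|pwp\|_2^2\leq(k^{-2}+\varepsilon^2)\tau(p).
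\]
So the partition has at least $(k^{-2}+\varepsilon^2)^{-1}$ members. Now let $k\to\infty$.
\end{proof}

An action of $\Gamma$ on an algebra with a unique tracial state is called \emph{strongly outer} if every $g\neq1$ extends to an outer automorphism of the weak closure in the GNS representation.

\begin{Theorem}\label{T:crossed}
Let $B$ be a unital simple infinite-dimensional ${\rm C}^*$-algebra with a unique tracial state and strict comparison with respect to it. Let $\Gamma$ be an exact discrete group with a strongly outer action on $B$. Then $B\rtimes_r\Gamma$, with its canonical trace, is selfless. In particular, it has strict comparison and stable rank one.
\end{Theorem}

\begin{proof}
The trace of $B$ is invariant because it is unique. Its composition with the canonical expectation is a faithful trace on $A=B\rtimes_r\Gamma$. The weak closure $\N$ of $B$ is a type ${\rm II}_1$ factor, and the weak closure of $A$ is $\M=\N\rtimes\Gamma$. As the action on $\N$ is outer, $\N'\cap\M=\CCC$, and $\M$ is a type ${\rm II}_1$ factor. Thus case (2) of Theorem~\ref{T:relative} applies, and $A$ is selfless. The last assertion follows from Theorem~\ref{T:Robert}.
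\end{proof}

\begin{thebibliography}{99}

\bibitem{AGKP} T. Amrutam, D. Gao, S. Kunnawalkam Elayavalli and G. Patchell, \emph{Strict comparison in reduced group ${\rm C}^*$-algebras}, Invent. Math. 242 (2025).

\bibitem{Arv} W. Arveson, \emph{Notes on extensions of ${\rm C}^*$-algebras}, Duke Math. J. 44 (1977), 329--355.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{${\rm C}^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{HT} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. 162 (2005), 711--775.

\bibitem{HKPR} B. Hayes, S. Kunnawalkam Elayavalli, G. Patchell and L. Robert, \emph{Selfless inclusions of ${\rm C}^*$-algebras}, preprint, 2025.

\bibitem{KR} E. Kirchberg and M. R\o rdam, \emph{Central sequence ${\rm C}^*$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014), 175--214.

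\bibitem{KW} E. Kirchberg and S. Wassermann, \emph{Exact groups and continuous bundles of ${\rm C}^*$-algebras}, Math. Ann. 315 (1999), 169--203.

\bibitem{Lin} H. Lin, \emph{Strict comparison and stable rank one}, J. Funct. Anal. 289 (2025).

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\mathcal Z$-absorption of nuclear ${\rm C}^*$-algebras}, Acta Math. 209 (2012), 179--196.

\bibitem{MS2} H. Matui and Y. Sato, \emph{$\mathcal Z$-stability of crossed products by strongly outer actions II}, Amer. J. Math. 136 (2014), 1441--1496.

\bibitem{OAI} OpenAI, \emph{Quadratic strong-operator paving over arbitrary maximal abelian subalgebras}, preprint, 2026, github.com/openai/math.

\bibitem{Oza} N. Ozawa, \emph{Proximality and selflessness for group ${\rm C}^*$-algebras}, arXiv:2508.07938.

\bibitem{Pim} M. Pimsner, \emph{A class of ${\rm C}^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\mathbb Z$}, Fields Inst. Commun. 12 (1997), 189--212.

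\bibitem{PP} M. Pimsner and S. Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 57--106.

\bibitem{Pop95} S. Popa, \emph{Free-independent sequences in type ${\rm II}_1$ factors and related problems}, Ast\'erisque 232 (1995), 187--202.

\bibitem{Pop99} S. Popa, \emph{The relative Dixmier property for inclusions of von Neumann algebras of finite index}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 743--767.

\bibitem{Pop14} S. Popa, \emph{Independence properties in subalgebras of ultraproduct ${\rm II}_1$ factors}, J. Funct. Anal. 266 (2014), 5818--5846.

\bibitem{Pop23} S. Popa, \emph{On the paving size of a subfactor}, Pure Appl. Math. Q. 19 (2023).

\bibitem{PV1} S. Popa and S. Vaes, \emph{Paving over arbitrary MASAs in von Neumann algebras}, Anal. PDE 8 (2015), 1001--1023.

\bibitem{PV2} S. Popa and S. Vaes, \emph{On the optimal paving over MASAs in von Neumann algebras}, Proc. Steklov Inst. Math. 293 (2016).

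\bibitem{Rob} L. Robert, \emph{Selfless ${\rm C}^*$-algebras}, Adv. Math. 478 (2025), 110409.

\bibitem{Sch} C. Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. 759 (2020), 291--304.

\bibitem{Shu} T. Shulman, \emph{Homotopy lifting, asymptotic homomorphisms, and traces}, preprint.

\bibitem{Voi} D. Voiculescu, \emph{A note on quasi-diagonal ${\rm C}^*$-algebras and homotopy}, Duke Math. J. 62 (1991), 267--271.

\bibitem{Wang} J. Wang, \emph{A uniform commutator bound in finite von Neumann algebras}, arXiv:2609.16932.

\bibitem{WFY} S. Wen, J. Fang and Z. Yao, \emph{On Dixmier's averaging theorem for operators in type ${\rm II}_1$ factors}, arXiv preprint, March 2023.

\end{thebibliography}

\end{document}
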